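\documentclass[a4paper,leqno,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\setlist[enumerate,1]{label=(\arabic*)}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{miniremark}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HM}{\mathscr{H}}
\newcommand{\cnt}[1]{\mathscr{C}^{#1}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\EL}{\mathcal{E}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\tnabla}{\widetilde{\nabla}}
\DeclareMathOperator{\Div}{div}

\title{Non-Conical Blow-ups and Arbitrary Scaling Dynamics\\
for Codimension-One Minimisers of Anisotropic Area}
\author{Claude}
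\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Suppose $Y$ is a vector field on a closed manifold. We construct a smooth uniformly convex norm on
$\R^4$ and a family of boundaries minimising the associated anisotropic area, each with one singular
point, on which dilations act as the flow of an arbitrarily small perturbation of~$Y$. In
particular, there is a minimiser with an isolated singularity at which no blow-up is a cone and the
density does not exist, and no monotonicity formula can hold for the corresponding integrand.
Non-conical blow-ups also occur in $\R^8$ for norms arbitrarily close in $\cnt2$ to the Euclidean one.
\end{abstract}

\paragraph*{\small MSC-classes 2020:} 49Q20, 49Q05, 53A10, 37L10

\section{Introduction}

Kolasiński and Santilli \cite{KS1,KS2} studied $n$-dimensional integral varifolds in $\R^{n+1}$ with
bounded anisotropic mean curvature. They obtained second order rectifiability and, on the
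unit-density layer, almost everywhere regularity, perpendicularity and locality. The anisotropic
Michael--Simon inequality \cite{DPP,FT,DGPR} has since supplied lower density bounds and completed
Allard's regularity theorem \cite{Al86}; see also \cite{DFT}. These works recover, by other means,
facts whose Euclidean proofs use the monotonicity formula. They do not recover the consequence on
which the study of \emph{singular} points rests: the density exists at every point and every blow-up
is a cone. Allard \cite{Al74} showed that the usual monotonicity identity is available only for
linear images of the area integrand. This leaves open whether some other quantity is monotone, or
whether blow-ups are cones for a different reason, at least for minimisers. The present paper answers
both questions in the negative. In fact, the rescalings of a minimiser at an isolated singularity can
follow essentially any finite dimensional dynamical system.

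\begin{theorem}\label{main}
Let $Y$ be a smooth vector field on a compact smooth manifold $M$ without boundary, let $k \ge 1$,
and let $\mathcal U$ be a $\cnt k$-neighbourhood of $Y$.

Then there exist a smooth uniformly convex norm $\phi$ on $\R^4$, a vector field $Y' \in \mathcal U$
with flow $\Phi$, a number $\varepsilon > 0$, and open sets $E_m \subseteq \R^4$ for $m \in M$ such that
\begin{enumerate}
\item $E_m$ is $\phi$-minimising (cf.~\ref{minimisers}), $0 \in \partial E_m$, and
  $\partial E_m \smallsetminus \{0\}$ is a smooth hypersurface;
\item $m \mapsto E_m$ is injective and continuous with respect to local convergence in measure;
\item $e^t E_m = E_{\Phi(\varepsilon t, m)}$ for $t \in \R$ and $m \in M$.
\end{enumerate}
If $p \ge 4$ and $M$ embeds in $\R^p$, the same holds in $\R^{2p}$ with $\phi$ arbitrarily close in
$\cnt2$ to the Euclidean norm.
\end{theorem}

Thus the blow-ups of $E_m$ at $0$ are exactly the sets $E_{m'}$ with $m'$ in the $\omega$-limit set
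of $m$, and $E_{m'}$ is a cone if and only if $Y'(m') = 0$. Taking for $M$ a circle gives the
following.

\begin{corollary}\label{periodic}
For every $n \ge 3$ there exist a smooth uniformly convex norm $\phi$ on $\R^{n+1}$, a
$\phi$-minimising set $E$ with $0 \in \partial E$, and $0 < r < 1$ such that $rE = E$ and no blow-up of
$E$ at $0$ is a cone. If $n = 3$, one may require that $0$ is the only singular point and
\[
  \Theta_*^3(\HM^3 \llcorner \partial E, 0) < \Theta^{*3}(\HM^3 \llcorner \partial E, 0).
\]
If $n \ge 7$, one may require that $\phi$ is arbitrarily close in $\cnt2$ to the Euclidean norm.

For these norms there is no real valued function $\mathcal M$ on the class of $\phi$-minimising sets
such that $t \mapsto \mathcal M(e^t E')$ is monotone for every $E'$ and is constant only if $E'$ is a cone.
\end{corollary}

\begin{corollary}\label{chaos}
For every integer $j$ there exist a smooth uniformly convex norm $\phi$ on $\R^4$ and a
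$\phi$-minimising set with one singular point, whose blow-ups at that point form a space homeomorphic
to a closed manifold of dimension at least $j$. None of them is a cone, and dilations act on them
with positive topological entropy.
\end{corollary}

The dimension in \ref{main} is the least possible, because minimisers in $\R^3$ are smooth by
Schoen, Simon and Almgren \cite{SSA}. Morgan \cite{Mo} showed that the cone over the Clifford torus
in $\R^4$ minimises an elliptic integrand; see \cite{MY} for other quadratic cones. Our examples are
graphs over Morgan's cone or over the Simons cones, uniformly close to the cone at all scales. For
the area integrand such a graph has a unique tangent cone by Simon's theorem \cite{Si}. In White's
examples of non-uniqueness for harmonic maps \cite{Wh} all blow-ups are still homogeneous, and the
non-conical tangents of Kolář \cite{Ko} occur for non-integral varifolds at points of density zero.
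We know of no earlier minimiser of an elliptic integrand with a non-conical blow-up. For a positive
result at boundary points see \cite{NR}.

The proof treats the logarithm of the distance to the vertex as time. Jacobi fields of homogeneity
one become neutral modes, and small solutions are governed by an ordinary differential equation on a
centre manifold, as in the work of Kirchgässner \cite{Ki} and Mielke \cite{Mi}. We change the norm in
a thin layer around the Gauss image of the cone. On the neutral modes $W_1,\dots,W_d$ this acts like
an arbitrary semilinear term (see \ref{layer}), and the reduced vector field becomes, to leading order,
\[
  m \mapsto \Bigl( \int \Psi_j(\omega)\, g\bigl(\omega, \textstyle\sum_i m_i W_i(\omega)\bigr) \ud\omega \Bigr)_{j = 1,\dots,d},
\]
where $g$ is at our disposal and $\Psi_j$ are the adjoint modes. The idea of realising vector fields
through such a formula, by making the products of the $\Psi_j$ with monomials in the $W_i$ linearly
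independent, is due to Poláčik \cite{Po}, who used it for scalar parabolic equations; see also
\cite{DP}. Minimality follows from a sub-calibration in the sense of De~Philippis and Paolini \cite{DPa}.

The main difficulty is that the problem is variational. If $\Psi_j = W_j$, which is the case for area
and for every norm having the full symmetry of the cone, the formula yields only gradient fields. We
identify in \ref{linear} a first order term of the Jacobi operator which is created by the
anisotropy and is not a gradient. We then tune the norm so that all $d$ neutral modes survive while
this term makes the $\Psi_j$ independent of them; see \ref{independent}. In $\R^4$ arbitrarily many
neutral modes are supplied by lattice points on a circle.

By \cite{SSA} the singular set of a minimiser has $\HM^{n-2}$ measure zero. If blow-ups were cones,
Federer's dimension reduction would bound its dimension by $n-3$. Corollary~\ref{periodic} rules out
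that argument, but we do not decide whether the bound itself holds.

\section{Preliminaries}

\subsection*{Notation}

\begin{miniremark}
We write $\mathbf U(a,r)$ and $\mathbf B(a,r)$ for open and closed balls, $\bullet$ for inner
products, and $\Theta^n_*$, $\Theta^{*n}$ for lower and upper densities. A positively homogeneous
function on $\R^{n+1}$ is called smooth if it is of class $\cnt\infty$ away from $0$, and its $\cnt k$
norms are taken on $\Sp^n$. A smooth norm $\phi$ is \emph{uniformly convex} if $\mathrm D^2\phi(\nu)$
is positive definite on $\nu^\perp$ for $\nu \in \Sp^n$. If $T$ is a differential operator and $g$ a
function, then $[T,g]w = T(gw) - gTw$.
\end{miniremark}

\subsection*{Minimisers and their blow-ups}

\begin{miniremark}\label{minimisers}
For a set $E \subseteq \R^{n+1}$ of locally finite perimeter with exterior normal $\nu_E$ put
\[
  \mathbf P_\phi(E,U) = \int_{U \cap \partial^* E} \phi(\nu_E) \ud\HM^n .
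\]
We call $E$ \emph{$\phi$-minimising} if $\mathbf P_\phi(E,U) \le \mathbf P_\phi(E',U)$ whenever $U$ is
an open ball and $E'$ agrees with $E$ outside a compact subset of $U$. The unit-density varifold of
$\partial^*E$ is then stationary for the integrand associated with $\phi$ as in \cite{KS2}. A
\emph{blow-up} of $E$ at $0$ is a limit, locally in measure, of $e^{t_i}E$ with $t_i \to \infty$. A
\emph{cone} is a set invariant under all dilations centred at $0$.
\end{miniremark}

\begin{lemma}[cf.~\cite{DPa}]\label{subcal}
Suppose $E$ is open and of locally finite perimeter, $E$ is bounded away from $0$ by a
$\cnt1$-hypersurface, and $X$ is a bounded $\cnt1$ vector field on $\R^{n+1} \smallsetminus \{0\}$ with
\begin{gather*}
  X \bullet \nu \le \phi(\nu) \ \text{ for all } \nu, \qquad
  X \bullet \nu_E = \phi(\nu_E) \ \text{ on } \partial E \smallsetminus \{0\}, \\
  \Div X \le 0 \ \text{ in } E, \qquad \Div X \ge 0 \ \text{ outside } E .
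\end{gather*}
Then $E$ is $\phi$-minimising.
\end{lemma}

\begin{proof}
Let $E'$ and $U$ be as in \ref{minimisers}. Choose $0 \le \zeta_r \le 1$ vanishing near $0$, equal to
$1$ outside $\mathbf B(0,r)$, with $|\nabla\zeta_r| \le 2/r$. By the Gauss--Green theorem
\[
  \int_{U \cap \partial^*E'} \zeta_r X \bullet \nu_{E'} - \int_{U \cap \partial E} \zeta_r X \bullet \nu_E
  = \int (\mathbf 1_{E'} - \mathbf 1_E) \Div(\zeta_r X) \ge -Cr^n .
\]
Let $r \to 0$.
\end{proof}

\subsection*{Invariant manifolds}

\begin{miniremark}\label{centre}
We use the centre manifold theorem for quasilinear equations in Hilbert spaces; see \cite{Mi} and
\cite[Chapter~2, Theorems 2.20 and 3.3]{HI}. Suppose $\mathcal Z \subseteq \mathcal X$ are Hilbert
spaces with compact dense inclusion, $T : \mathcal Z \to \mathcal X$ is bounded and linear, and
\begin{enumerate}
\item for real $y$ with $|y|$ large, $\mathbf i y - T$ is invertible and
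  $\|(\mathbf i y - T)^{-1}\|_{\mathcal X \to \mathcal X} \le C/|y|$;
\item $0$ is the only eigenvalue of $T$ on the imaginary axis, and it is semisimple.
\end{enumerate}
The rest of the spectrum then has positive distance from the imaginary axis. Let $\Pi$ be the
spectral projection onto $\ker T$. Suppose $R$ is a smooth map from a neighbourhood of $0$ in
$\mathcal Z \times \R^j$ to $\mathcal X$ with $R(0,0) = 0$ and $\mathrm D_1R(0,0) = 0$, and consider
\begin{equation}\label{abstract}
  V' = TV + R(V,\mu).
\end{equation}
Then for each $k$ there is a $\cnt k$ map $\Xi$ from a neighbourhood of $0$ in $\ker T \times \R^j$ to
$\mathcal Z \cap \ker\Pi$, with $\Xi(0,0) = 0$, having the following properties for small $\mu$. Every
solution of \eqref{abstract} on $\R$ which stays in a fixed neighbourhood of $0$ lies on the graph of
$\Xi(\cdot,\mu)$. Conversely, if $m$ solves
\[
  m' = \Pi R(m + \Xi(m,\mu),\mu)
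\]
in a fixed neighbourhood of $0$ in $\ker T$, then $m + \Xi(m,\mu)$ solves \eqref{abstract}.
\end{miniremark}

\begin{miniremark}\label{persist}
Let $M$, $Y$, $k$, $\mathcal U$ be as in \ref{main}, with $M$ a submanifold of
$\mathbf U(0,1) \subseteq \R^d$. There is a nonempty $\cnt{k+1}$-open set $\mathcal V$ of vector fields on
$\mathbf B(0,1)$ with the following property. Each member of $\mathcal V$ has a compact invariant
submanifold $M'$, in a prescribed neighbourhood of $M$, which the nearest point projection maps
diffeomorphically onto $M$, carrying the field to an element of $\mathcal U$.

Indeed, identify a neighbourhood of $M$ with a part of its normal bundle, lift $Y$ horizontally, and
subtract a large multiple of the position vector in the fibres. For the resulting field $M$ is
invariant and $(k+1)$-normally hyperbolic. Such manifolds persist, and vary continuously in
$\cnt{k+1}$, under $\cnt{k+1}$-small perturbations; see \cite{Fe} and \cite[Theorem~4.1]{HPS}. By the
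Weierstrass theorem $\mathcal V$ contains a polynomial vector field.
\end{miniremark}

\section{Graphs over the cone}

\begin{miniremark}\label{cases}
From now on we assume that
\[
  \text{either} \quad p = 2 \text{ and } q \ge 10 \text{ is an even integer}, \qquad
  \text{or} \quad p \ge 4 \text{ and } q = 2 .
\]
We set $n = 2p-1$, $\lambda = (p-1)q$, and $L = \Sp^{p-1} \times \Sp^{p-1}$ with the product metric.
Points of $L$ are written $\omega = (\xi,\eta)$. For a tangent vector $e = (e_1,e_2)$ of $L$ put
$\tilde e = (e_1,-e_2)$, and let
\[
  \tnabla = (\nabla_\xi, -\nabla_\eta), \qquad \Delta = \Delta_\xi + \Delta_\eta, \qquad
  \Box = \Delta_\xi - \Delta_\eta .
\]
For points $(x,y)$ and normals $\nu = (\nu_1,\nu_2)$ in $\R^p \times \R^p$ we use the coordinates
\[
  (x,y) = e^t\bigl((1+\sigma)\xi, (1-\sigma)\eta\bigr), \qquad
  \nu = N\bigl((1-s)\xi^*, -(1+s)\eta^*\bigr),
\]
where $t \in \R$, $N > 0$, $|\sigma| \le 1$, $|s| \le 1$, and $\omega^* = (\xi^*,\eta^*) \in L$. The cone
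$|x| = |y|$ is $\{\sigma = 0\}$ and its normals form $\{s = 0\}$. Our starting point is the smooth norm
\[
  \phi_q(\nu) = \bigl(\tfrac12|\nu_1|^q + \tfrac12|\nu_2|^q\bigr)^{1/q}
  = N\bigl(1 + \tfrac12(q-1)s^2 + O(s^4)\bigr).
\]
Its Hessian is positive definite on $\nu^\perp$ where $|s| < 1$, and $\sqrt2\,\phi_2$ is the Euclidean norm.
\end{miniremark}

\begin{miniremark}\label{graphs}
For $u : \R \times L \to \R$ of class $\cnt2$ with $|u| < 1/4$ and bounded gradient define
\[
  E_u = \{\sigma < u(t,\omega)\} \subseteq \R^{n+1} \smallsetminus \{0\}.
\]
Then $e^{t_0}E_u = E_{u(\cdot - t_0,\cdot)}$. With $v = u + u_t$, the exterior normal
$2e^t\nabla(\sigma - u)$ of $E_u$ equals
\begin{equation}\label{normal}
  \nu = \Bigl((1-v)\xi - \frac{2\nabla_\xi u}{1+u},\ -(1+v)\eta - \frac{2\nabla_\eta u}{1-u}\Bigr).
\end{equation}
Lebesgue measure is $2e^{(n+1)t}(1-\sigma^2)^{p-1} \ud t \ud\sigma \ud\omega$. Hence, for any smooth
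positively $1$-homogeneous function $\psi$, the $\psi$-area element of $\partial E_u$ is
\[
  e^{nt} \Lag_\psi \ud t \ud\omega, \qquad
  \Lag_\psi(\omega,u,u_t,\nabla u) = (1-u^2)^{p-1}\psi(\nu).
\]
Define
\[
  \EL_\psi(u) = (\partial_t + n)\frac{\partial\Lag_\psi}{\partial u_t}
  + \Div_L \frac{\partial\Lag_\psi}{\partial\nabla u} - \frac{\partial\Lag_\psi}{\partial u}.
\]
This is a function of $\omega$ and the $2$-jet $j^2u$ of $u$, and it is linear in $\psi$. If the graph of
$u$ is locally a level set of a function $\Theta$ with $\partial_\sigma\Theta > 0$, comparing the two
expressions for the first variation gives, on that graph,
\begin{equation}\label{curvature}
  e^t \Div\bigl(\nabla\psi(\nabla\Theta)\bigr) = -\tfrac12(1-u^2)^{1-p}\,\EL_\psi(u).
\end{equation}
\end{miniremark}

\begin{lemma}\label{linear}
Suppose $g_0$, $g_1$, $a$ are smooth functions on $L$, $g_1 = (p-1)^{-1}\Box g_0$, and
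\[
  \psi = N\bigl(g_0(\omega^*) + g_1(\omega^*)s + \tfrac12 a(\omega^*)s^2 + O(s^3)\bigr).
\]
Put $b = \nabla g_0 + \tnabla g_1$ and $\mathcal D = 2b \bullet \nabla + \Div b = [\Delta,g_0] + [\Box,g_1]$.

Then $\EL_\psi(0) = 0$, and the linearisation of $\EL_\psi$ at $0$ is
$u \mapsto au_{tt} + P_1u_t + P_0u$, where
\[
  P_1 = na - 2\mathcal D, \qquad
  P_0u = \Div(\mathbf A\nabla u) - 2n\, b \bullet \nabla u + \bigl((n-1)(g_0+a) - 2\Box g_1\bigr)u
\]
and $\mathbf A$ is the symmetric form
$\mathbf A(e,e) = 2g_0|e|^2 - 2g_1\, e \bullet \tilde e + 4\nabla^2g_0(\tilde e,\tilde e)$. In particular,
\begin{equation}\label{skew}
  P_0^* - P_0 = 2n\mathcal D .
\end{equation}
For $\psi = \phi_q$ one has $a = q-1$, $P_1 = na$, and $P_0 = 2(\Delta + \lambda)$.
\end{lemma}

\begin{proof}
Let $O_3$ denote terms of third order in $(u,u_t,\nabla u)$. From \eqref{normal} we get
\[
  |\nu_1| = 1 - v + 2|\nabla_\xi u|^2 + O_3, \qquad |\nu_2| = 1 + v + 2|\nabla_\eta u|^2 + O_3 .
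\]
Up to $O_3$, the vectors $\xi^*$ and $\eta^*$ are the normalisations of $\xi - 2(1+u_t)\nabla_\xi u$ and
$\eta + 2(1-u_t)\nabla_\eta u$. Therefore
\[
  N = 1 + |\nabla u|^2 + O_3, \quad s = v - \nabla u \bullet \tnabla u + O_3, \quad
  \omega^* = \exp_\omega\bigl(-2\tnabla u - 2u_t\nabla u + O_3\bigr).
\]
Substituting, we obtain
\begin{equation}\label{expansion}
\begin{split}
  \Lag_\psi = g_0 &+ \bigl(g_1v - 2\tnabla g_0 \bullet \nabla u\bigr)
  + \tfrac12\mathbf A(\nabla u,\nabla u) - (p-1)g_0u^2 + \tfrac12av^2 \\
  &- 2u_t\, b \bullet \nabla u - 2u\,\tnabla g_1 \bullet \nabla u + O_3 .
\end{split}
\end{equation}
The linear part gives $\EL_\psi(0) = (n-1)g_1 - 2\Box g_0 = 0$, since $n - 1 = 2(p-1)$. In the quadratic
part, the last three terms contribute to the linearisation, respectively,
\[
  a\bigl(u_{tt} + nu_t + (n-1)u\bigr), \qquad -2\mathcal Du_t - 2n\, b \bullet \nabla u, \qquad -2u\Box g_1 ,
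\]
and the first two contribute $\Div(\mathbf A\nabla u) + (n-1)g_0u$.
\end{proof}

\begin{lemma}\label{layer}
Let $\mathcal H$ be a finite dimensional normed space of smooth functions $h(\omega,S)$ on $L \times \R$
which are even in $\omega$ and vanish for $|S| \ge 2$. For $h \in \mathcal H$ and $0 < \delta < 1/4$ define
\[
  f_{h,\delta}(\nu) = \delta^2 N\, h(\omega^*, s/\delta).
\]
Then $f_{h,\delta}$ is smooth and even, and $\|f_{h,\delta}\|_{\cnt2} \le C|h|$ with $C$ independent of
$\delta$. On bounded sets of jets the expression $\delta^{-1}\EL_{f_{h,\delta}}(\delta U)$ extends smoothly
across $\delta = 0$ as a function of $(\omega, j^2U, h, \delta)$. It is linear in $h$, and its value at
$\delta = 0$ is
\[
  (\partial_t + n - 1)\bigl[h_S(\omega, U + U_t)\bigr].
\]
\end{lemma}

\begin{proof}
The first assertions are clear, as $-\nu$ has coordinates $(N,s,-\omega^*)$. The expression in question
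is formed as in \ref{graphs} from the Lagrangian $(1-\delta^2U^2)^{p-1}N\,h(\omega^*,s/\delta)$, where
$N$, $s$, $\omega^*$ are evaluated at the $1$-jet of $\delta U$. Since $s$ vanishes at the zero jet, $s/\delta$
is smooth across $\delta = 0$, with value $U + U_t$ there. So the Lagrangian is smooth, and it equals
$h(\omega,U+U_t)$ at $\delta = 0$.
\end{proof}

\section{Minimality of small graphs}

\begin{miniremark}\label{cutoffs}
Fix smooth functions $\zeta, \zeta_1 : \R \to [0,1]$ such that $\zeta = 1$ on $[-1/4,1/4]$, $\zeta$ has
support in $(-1/2,1/2)$, $\zeta_1(s) = 0$ for $|s| \le 1/2$, and $\zeta_1(s) = 1$ for $|s| \ge 3/4$.
\end{miniremark}

\begin{theorem}\label{minimal}
Let $\mathcal H$ be as in \ref{layer}. There exists $\varepsilon_0 > 0$ with the following property. Suppose
$\psi$ is smooth, even and positively $1$-homogeneous, $\psi = \phi_q$ where $|s| \ge 1/2$,
$h \in \mathcal H$, $\delta > 0$, and
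\[
  \|\psi - \phi_q\|_{\cnt3} + |h| + \delta \le \varepsilon_0 .
\]
Put $\phi' = \psi + f_{h,\delta}$ and $\phi(\nu) = \phi'(\nu) + \delta\zeta_1(s)|\nu|$.

Then $\phi$ is a smooth uniformly convex norm, and $E_u$ is $\phi$-minimising whenever
$\EL_{\phi'}(u) = 0$ and $|j^2u| \le \delta$ on $\R \times L$.
\end{theorem}

\begin{proof}
Where $|s| \le 3/4$, both $\phi'$ and $\phi$ are $\cnt2$-close to $\phi_q$, so their Hessians are positive
definite on $\nu^\perp$. Where $|s| \ge 3/4$, we have $\phi' = \phi_q$ and $\phi = \phi_q + \delta|\cdot|$.
Thus $\phi' \le \phi$ are norms and $\phi$ is uniformly convex.

We first treat the cone. Let $A = 1/2$ if $p = 2$ and $A = 5/2$ if $p \ge 4$, and let $B = A(q-1)$. In both
cases of \ref{cases} we have $B > 1$ and
\begin{equation}\label{exponents}
  2(p-1)(B-1) > B(A+1).
\end{equation}
Put $\Theta_0 = |x|^{A+1} - |y|^{A+1}$ and $X_0 = \nabla\phi_q(\nabla\Theta_0)$. Up to a positive constant factor,
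\[
  X_0 = \bigl(|x|^{Aq} + |y|^{Aq}\bigr)^{(1-q)/q}\bigl(|x|^{B-1}x, -|y|^{B-1}y\bigr),
\]
which is of class $\cnt1$ away from $0$. Its divergence is a positive multiple of
\[
  (p-1)\bigl(|x|^{2B+A-1} - |y|^{2B+A-1}\bigr) - (B+p-1)(|x||y|)^{B-1}\bigl(|x|^{A+1} - |y|^{A+1}\bigr).
\]
For $|x| = e^z$ and $|y| = e^{-z}$ with $z \ge 0$, the convexity of $\sinh$ on $[0,\infty)$ bounds this
from below by
\[
  2\Bigl((p-1)\frac{2B+A-1}{A+1} - (B+p-1)\Bigr)\sinh\bigl((A+1)z\bigr),
\]
and the coefficient is positive by \eqref{exponents}. Hence $H_0 = e^t\Div X_0$ is an odd function of
$\sigma$ alone, with
\begin{equation}\label{sign}
  H_0(\sigma) > 0 \quad \text{for } 0 < \sigma \le 1, \qquad H_0'(0) > 0 .
\end{equation}

Write $\Theta_0 = e^{(A+1)t}\theta(\sigma)$, so that $\theta$ is odd and $\theta' > 0$. Given $u$, define
\[
  \Theta_u = e^{(A+1)t}\,\theta\bigl(\sigma - \zeta(\sigma)u(t,\omega)\bigr), \qquad
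  X = \nabla\phi'(\nabla\Theta_u), \qquad H = e^t\Div X .
\]
Then $E_u = \{\Theta_u < 0\}$ and $X \bullet \nu \le \phi'(\nu) \le \phi(\nu)$ for all $\nu$. Equality holds
for the exterior normal of $E_u$, since $|s| < 1/2$ for that normal. By \ref{subcal} it suffices to
show that $H$ has the sign of $\sigma - u$.

The $s$-coordinate of $\nabla\Theta_0$ is $(|y|^A - |x|^A)/(|x|^A + |y|^A)$. So there is
$\sigma_1 < 1$, depending only on $A$, such that $X = X_0$ where $|\sigma| \ge \sigma_1$. On
$\{|\sigma| \le \sigma_1\}$ write $H = H_1 + H_2$ according to $\phi' = \psi + f_{h,\delta}$. The functions
$H_1$ and $\partial_\sigma H_1$ are expressed through $\sigma$, $\omega$, $j^2u$, and derivatives of $\psi$ of
order at most three, with no explicit dependence on $t$. Hence they tend uniformly to $H_0$ and $H_0'$
as $\varepsilon_0 \to 0$.

The directions of $\nabla\Theta_u$ and $\nabla\Theta_0$ differ by $O(\delta)$, so $H_2$ vanishes unless
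$|\sigma| \le C\delta$. At such a point the level set of $\Theta_u$ is locally the graph of $u + Z(t)$, where
$Z' = -(A+1)\theta(Z)/\theta'(Z)$ and $Z$ has the value $\sigma - u$ at the point. Its $2$-jet is
$j^2u + J(\sigma - u)$, where $J$ is a fixed smooth map with $J(0) = 0$. This jet is $O(\delta)$ and its
$\sigma$-derivative is bounded. By \eqref{curvature} and \ref{layer},
\[
  |H_2| \le C|h|\delta, \qquad |\partial_\sigma H_2| \le C|h| .
\]
Thus $H$ and $\partial_\sigma H$ are uniformly close to $H_0$ and $H_0'$ on $\{|\sigma| \le \sigma_1\}$.
Moreover, $H = 0$ where $\sigma = u$, by \eqref{curvature}. In view of \eqref{sign}, $H$ has the sign of
$\sigma - u$ if $\varepsilon_0$ is small.
\end{proof}

\section{Jacobi fields and their adjoints}

\begin{miniremark}\label{group}
Let $G$ be a closed subgroup of $\mathbf O(p) \times \mathbf O(p)$ containing $-\mathbf 1$. From now on
all functions on $L$ are required to be $G$-invariant, and kernels and adjoints are taken in this
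class. Let $w = (w_1,\dots,w_d)$ be a basis of $K = \ker(\Delta + \lambda)$. A polynomial map
$f : \R^d \to \R^d$ is called \emph{tangential} if $m \bullet f(m) = 0$ for all $m$.
\end{miniremark}

\begin{definition}\label{admissible}
Let $D \ge 1$. We say that $(p,q,G)$ is \emph{$D$-admissible} if the following conditions hold.
\begin{enumerate}
\item No nonzero homogeneous polynomial $g$ of degree at most $D+1$ satisfies $g(w) = 0$.
\item There are smooth functions $\beta$ and $\chi = (\chi_1,\dots,\chi_d)$ such that
  \[
    (\Delta + \lambda)\chi_j = [\Box,\gamma]w_j, \qquad \text{where } \gamma = (p-1)^{-1}\Box\beta,
  \]
  with this property: if $f$ is tangential and homogeneous of degree $i \le D$, and
  $\chi \bullet f(w) = g(w)$ for a homogeneous polynomial $g$ of degree $i+1$, then $f = 0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{torus}
Let $p = 2$. For all positive integers $D$ and $J$ there are $q$ and $G$ such that $(2,q,G)$ is
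$D$-admissible and $d = 2^{J+1}$.
\end{lemma}

\begin{proof}
Use angles $\vartheta \in \R^2/2\pi\mathbf Z^2$ on $L$. Let $G$ be generated by $-\mathbf 1$, which acts as
$\vartheta \mapsto \vartheta + (\pi,\pi)$, and by the map acting as $\vartheta \mapsto -\vartheta$. Choose Gaussian
primes $\pi_1,\dots,\pi_J$ such that $|\pi_i|^2$ is a prime congruent to $1$ modulo $4$ and
\[
  |\pi_i| > 2^{i+1}(D+1)\,|\pi_1\cdots\pi_{i-1}| .
\]
Put $q = \lambda = 2|\pi_1\cdots\pi_J|^2$. Up to sign, the points of $\mathbf Z^2 = \mathbf Z[\mathbf i]$ of
squared length $\lambda$ are the $d = 2^{J+1}$ numbers
\[
  \epsilon\,(1+\mathbf i)\,\pi_1'\cdots\pi_J', \qquad \epsilon \in \{1,\mathbf i\}, \quad \pi_i' \in \{\pi_i,\bar\pi_i\}.
\]
Call them $\kappa_1,\dots,\kappa_d$. Each has even coordinate sum, so the functions
$w_j = \cos(\kappa_j \bullet \vartheta)$ form a basis of $K$.

There is no nontrivial integer relation $\sum n_j\kappa_j = 0$ with all $|n_j| \le 2D+2$. Indeed, it would give
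a relation among the products $\pi_1'\cdots\pi_J'$ with Gaussian integer coefficients of modulus at most
$4(D+1)$. This has the form $\pi_J\alpha_1 + \bar\pi_J\alpha_2 = 0$ with $|\alpha_2| < |\pi_J|$. Since $\pi_J$
divides $\alpha_2$, we get $\alpha_1 = \alpha_2 = 0$, and we conclude by induction on $J$.

Consequently, a Laurent polynomial in the functions $z_j = \exp(\mathbf i\,\kappa_j \bullet \vartheta)$ with
exponents in $[-D-1,D+1]$ vanishes on $L$ only if it vanishes formally. As $2w_j = z_j + z_j^{-1}$, this
proves \ref{admissible}(1).

Choose $\kappa = (\kappa',\kappa'') \in \mathbf Z^2$ with even coordinate sum, not parallel to any $\kappa_j$, with
\[
  \kappa'\kappa''(\kappa'^2 - \kappa''^2) \ne 0 \quad \text{and} \quad |\kappa| > 2(D+1)\sqrt\lambda .
\]
Let $\gamma = 2\cos(\kappa \bullet \vartheta)$ and $\beta = \gamma/(\kappa''^2 - \kappa'^2)$. The equation for $\chi_j$ is
solved by
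\[
  \chi_j = \operatorname{Re}\Bigl(e^{\mathbf i\kappa \bullet \vartheta}\bigl(c(\kappa_j)z_j + c(-\kappa_j)z_j^{-1}\bigr)\Bigr),
  \qquad c(e) = \frac{\tilde\kappa \bullet (\kappa + 2e)}{\kappa \bullet (\kappa + 2e)} .
\]
The equality $c(\kappa_j) = c(-\kappa_j)$ is equivalent to the vanishing of
\[
  |\kappa|^2\,\tilde\kappa \bullet \kappa_j - (\tilde\kappa \bullet \kappa)(\kappa \bullet \kappa_j)
  = \det(\kappa,\tilde\kappa)\det(\kappa,\kappa_j),
\]
so it fails for every $j$. Suppose $\chi \bullet f(w) = g(w)$ as in \ref{admissible}(2). The closed discs of
radius $(D+1)\sqrt\lambda$ about $0$, $\kappa$, $-\kappa$ are disjoint. Retaining the frequencies in the disc
about $\kappa$, we obtain the formal identity
\[
  \textstyle\sum_j f_j(w)\bigl(c(\kappa_j)z_j + c(-\kappa_j)z_j^{-1}\bigr) = 0 .
\]
Replace one variable $z_j$ by $z_j^{-1}$, which leaves $w$ unchanged, and subtract. This gives
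$f_j(w)\bigl(c(\kappa_j) - c(-\kappa_j)\bigr)(z_j - z_j^{-1}) = 0$, whence $f_j = 0$.
\end{proof}

\begin{lemma}\label{spheres}
Let $p \ge 4$, and let $G$ be generated by $-\mathbf 1$ and the orthogonal maps of the second factor which
fix its first coordinate. Then $d = p$ and $(p,2,G)$ is $D$-admissible for every $D$.
\end{lemma}

\begin{proof}
The eigenvalues of $-\Delta$ on $\Sp^{p-1}$ are $0, p-1, 2p, \dots$, and $\lambda = 2(p-1)$. So $K$ has the
basis $w_j = \xi_j\eta_1$ for $j = 1,\dots,p$, and \ref{admissible}(1) is clear.

Let $Z_i(\eta_1)$ be a zonal harmonic of degree $2i+1$ and put $\gamma = \sum_{i=1}^p \xi_iZ_i(\eta_1)$. Each
summand is invariant and is an eigenfunction of $\Box$ with nonzero eigenvalue, so $\beta$ exists. Since
$\Box w_j = 0$, we must solve $(\Delta + \lambda)\chi_j = \Box(\gamma w_j)$. This amounts to multiplying the
component of $\gamma w_j$ in the joint eigenspace of $(-\Delta_\xi,-\Delta_\eta)$ with eigenvalues
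$(\mu_1,\mu_2)$ by
\[
  c(\mu_1,\mu_2) = \frac{\mu_1 - \mu_2}{\mu_1 + \mu_2 - \lambda} = 1 - \frac{2\mu_2 - \lambda}{\mu_1 + \mu_2 - \lambda}.
\]
The function $\eta_1Z_i$ is a sum of zonal harmonics of degrees $2i$ and $2i+2$, the latter nonzero. Hence
$\mu_2 \ge 2p > \lambda$, and $c(0,\mu_2) \ne c(2p,\mu_2)$. The function $\xi_i\xi_j$ is the sum of
$\xi_i\xi_j - \delta_{ij}/p$, for which $\mu_1 = 2p$, and $\delta_{ij}/p$, for which $\mu_1 = 0$. It follows that
\[
  \chi_j = \xi_j \textstyle\sum_i \xi_iA_i(\eta_1) + B_j(\eta_1)
\]
with polynomials $A_i$, $B_j$, where $B_j$ has degree exactly $2j+2$. If $f$ is tangential and homogeneous
of degree $i$, then
\[
  \chi \bullet f(w) = \eta_1^i \textstyle\sum_j f_j(\xi)B_j(\eta_1), \qquad \text{while} \quad g(w) = \eta_1^{i+1}g(\xi).
\]
The polynomials $\eta_1, B_1,\dots,B_p$ have distinct degrees, so equality forces $f = 0$.
\end{proof}

\begin{theorem}\label{independent}
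Suppose $(p,q,G)$ is $D$-admissible. There are smooth functions $\alpha_\tau$ on $L$, tending to $0$ in
$\cnt\infty$ as $\tau \to 0$, such that for small $\tau \ne 0$ the operator $P_0$ associated by \ref{linear} with
\[
  \psi_\tau = \phi_q + N\zeta(s)\bigl(\tau\beta(\omega^*) + \tau\gamma(\omega^*)s + \tfrac12\alpha_\tau(\omega^*)s^2\bigr)
\]
has the following properties.
\begin{enumerate}
\item $\ker P_0$ and $\ker P_0^*$ have bases $W = (W_1,\dots,W_d)$ and $\Psi = (\Psi_1,\dots,\Psi_d)$ which
  tend to $w$ in $\cnt2$ as $\tau \to 0$.
\item For each $i \le D$, the products of $\Psi_1,\dots,\Psi_d$ with the monomials of degree $i$ in $W$ are
  linearly independent.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\mathcal D_1 = [\Delta,\beta] + [\Box,\gamma]$, a skew-adjoint operator. Since
$(\Delta + \lambda)(\beta w_j) = [\Delta,\beta]w_j$, we may add to $\chi_j$ the function $\beta w_j$ and an element
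of $K$ to achieve
\[
  (\Delta + \lambda)\chi_j = \mathcal D_1w_j, \qquad \chi_j \perp K .
\]
The property of $\chi$ stated in \ref{admissible}(2) is unaffected, because $\beta w \bullet f(w) = 0$ for
tangential $f$. Applied to linear $f$, together with \ref{admissible}(1), it shows that the $d^2$ functions
\begin{equation}\label{products}
  w_iw_j \quad (i \le j), \qquad w_i\chi_j - w_j\chi_i \quad (i < j)
\end{equation}
are linearly independent. Let $\mathcal A$ be their span, and consider $P_0$ with an arbitrary
$\alpha \in \mathcal A$ in place of $\alpha_\tau$. By \ref{linear},
\[
  P_0 = 2(\Delta + \lambda) + (n-1)\alpha \quad \text{if } \tau = 0, \qquad P_0^* - P_0 = 2n\tau\mathcal D_1 .
\]

The operator $\Delta + \lambda$ is invertible on $K^\perp$. Hence for small $(\tau,\alpha)$ there are unique
smooth functions $W_j, \Psi_j \in w_j + K^\perp$ with $P_0W_j \in K$ and $P_0^*\Psi_j \in K$, and they depend
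smoothly on $(\tau,\alpha)$. For the same reason both kernels have dimension at most $d$. Define
\[
  Q_{ij} = \int_L W_iP_0W_j = \int_L w_iP_0W_j, \qquad S_{ij} = Q_{ij} + Q_{ji}, \qquad
  T_{ij} = \int_L W_i\mathcal D_1W_j .
\]
The matrix $T$ is skew and $Q_{ji} - Q_{ij} = 2n\tau T_{ij}$. Both $S$ and $T$ vanish at
$(\tau,\alpha) = (0,0)$, the latter because $\mathcal D_1w_j \perp K$. Denote by a dot the derivative at this
point in the direction $\alpha \in \mathcal A$. Then $2(\Delta + \lambda)\dot W_j + (n-1)\alpha w_j \in K$, so
\begin{align*}
  \dot S_{ij} &= 2(n-1)\int_L \alpha w_iw_j, \\
  \dot T_{ij} &= \int_L \bigl(\chi_j(\Delta + \lambda)\dot W_i - \chi_i(\Delta + \lambda)\dot W_j\bigr)
  = -\frac{n-1}{2}\int_L \alpha\,(w_i\chi_j - w_j\chi_i).
\end{align*}
By the independence of \eqref{products}, $\alpha \mapsto (\dot S,\dot T)$ is an isomorphism from $\mathcal A$
onto the pairs of a symmetric and a skew matrix. The implicit function theorem gives
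$\alpha_\tau \in \mathcal A$ with $\alpha_0 = 0$ for which $S = T = 0$. Then $Q = 0$, that is, $P_0W_j = 0$.
Moreover,
\[
  \int_L w_jP_0^*\Psi_i = \int_L W_jP_0^*\Psi_i = \int_L \Psi_iP_0W_j = 0,
\]
so $P_0^*\Psi_i = 0$. This proves (1).

Since $P_0^*(\Psi_j - W_j) = -2n\tau\mathcal D_1W_j$ and $\Psi_j - W_j \perp K$, we have
$\tau^{-1}(\Psi - W) \to -n\chi$ uniformly as $\tau \to 0$. In the space of homogeneous polynomial maps of
degree $i$, fix a complement to the tangential ones. For $f'$ tangential and $f''$ in the complement,
\[
  \Psi \bullet (\tau^{-1}f' + f'')(W) = \tau^{-1}(\Psi - W) \bullet f'(W) + \Psi \bullet f''(W)
  \longrightarrow -n\chi \bullet f'(w) + w \bullet f''(w).
\]
If the limit vanishes, then $f' = 0$ by \ref{admissible}(2). Then $f''$ is tangential by
\ref{admissible}(1), so $f'' = 0$. Thus the limit is an injective linear function of $(f',f'')$. As the
domain is finite dimensional, the left-hand side is injective for small $\tau \ne 0$, which is (2).
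\end{proof}

\begin{remark}
The part $\nabla g_0$ of the drift $b$ in \ref{linear} is a gradient. To first order it multiplies all
adjoint modes by one common function, and so cannot produce \ref{independent}(2). The whole effect comes
from $\tnabla g_1$, where $g_1$ is forced by the requirement that the cone remain stationary.
\end{remark}

\section{Prescribing the action of dilations}

\begin{theorem}\label{realise}
Suppose $(p,q,G)$ is $D$-admissible, $k \ge 1$, and $\tau \ne 0$ is small. There exists $\rho > 0$ with the
following property.

For every polynomial vector field $Y$ on $\R^d$ of degree at most $D$ and every small $\varepsilon > 0$ there
are a smooth uniformly convex norm $\phi$ on $\R^{2p}$ and a $\cnt k$ vector field $Y_\varepsilon$ on
$\mathbf B(0,\rho) \subseteq \R^d$, with local flow $\Phi$, such that
\[
  \|\phi - \psi_\tau\|_{\cnt2} + \|Y_\varepsilon - Y\|_{\cnt k} = O(\varepsilon).
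\]
To each $m$ whose trajectory stays in $\mathbf B(0,\rho)$ for all times there corresponds a smooth function
$u_m$ on $\R \times L$ such that
\begin{enumerate}
\item $E_{u_m}$ is $\phi$-minimising;
\item $m \mapsto u_m$ is injective, and continuous for locally uniform convergence;
\item $e^tE_{u_m} = E_{u_{\Phi(\varepsilon t,m)}}$ for $t \in \R$;
\item $\varepsilon^{-2}u_m(t,\cdot) = \Phi(-\varepsilon t,m) \bullet W + O(\varepsilon)$ and
  $\varepsilon^{-2}\partial_tu_m(t,\cdot) = O(\varepsilon)$ in $\cnt1(L)$, uniformly in $t$ and $m$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $a$, $P_1$, $P_0$, $W$, $\Psi$ belong to $\psi_\tau$. Using Sobolev spaces of invariant functions on $L$, set
\begin{gather*}
  \mathcal Z = H^{p+4} \times H^{p+3}, \qquad \mathcal X = H^{p+3} \times H^{p+2}, \\
  T_\tau(U,U') = \bigl(U', -a^{-1}(P_1U' + P_0U)\bigr).
\end{gather*}

\emph{The linear part.} On the eigenspace of $-\Delta$ with eigenvalue $\lambda'$, the operator $T_0$ is the matrix
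\[
  \begin{pmatrix} 0 & 1 \\ c & -n \end{pmatrix}, \qquad c = \frac{2(\lambda' - \lambda)}{q-1}.
\]
Its eigenvalues solve $z^2 + nz = c$. One of them is imaginary only if $c = 0$, in which case they are
$0$ and $-n$. The resolvent at $\mathbf iy$ is
\[
  \frac{1}{-y^2 + \mathbf iny - c}\begin{pmatrix} n + \mathbf iy & 1 \\ c & \mathbf iy \end{pmatrix},
\]
and for large $|y|$ the denominator has modulus at least $(1 + y^2 + \lambda')/C$. In $\mathcal X$ the first
component carries the additional weight $(1+\lambda')^{1/2}$, so \ref{centre}(1) follows. Thus $T_0$ satisfies
the hypotheses of \ref{centre}, with $\ker T_0 = K \times \{0\}$.

Fix a small closed disc about $0$ containing no other eigenvalue of $T_0$. The resolvent of $T_0$ is
uniformly bounded from $\mathcal X$ to $\mathcal Z$ on the boundary of the disc and on the imaginary axis
outside it. Since $T_\tau \to T_0$ as operators from $\mathcal Z$ to $\mathcal X$, a Neumann series shows that the
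same is true of $T_\tau$, that \ref{centre}(1) persists, and that the spectral projection of $T_\tau$ for the
disc has rank $d$. By \ref{independent}(1) the kernel of $T_\tau$ has dimension $d$, so \ref{centre}(2) holds too.

The functionals
\[
  \ell_j(U,U') = \int_L \Psi_j\,(aU' + P_1U)
\]
vanish on the image of $T_\tau$, since $P_0^*\Psi_j = 0$. The matrix $\ell_j(W_i,0)$ is close to
$n(q-1)\int_L w_iw_j$, hence invertible. Changing the basis $\Psi$, which preserves \ref{independent}(2), we
may assume that it is the identity. If $m \in \R^d$ is identified with $(m \bullet W,0) \in \ker T_\tau$, then
$\Pi = (\ell_1,\dots,\ell_d)$.

\emph{The space of perturbations.} By \ref{independent}(2), for each $i \le D$ the integrals of a smooth
invariant function $g$ against the products listed there can be prescribed arbitrarily. Hence
\[
  m \mapsto (n-1)\int_L \Psi\, g\,(m \bullet W)^i
\]
can be any homogeneous polynomial vector field of degree $i$. Take finitely many functions
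$g(\omega)S^{i+1}/(i+1)$ realising a basis of the fields of degree at most $D$, and multiply them by a cut-off
in $S$ which equals $1$ for $|S| \le 1$ and vanishes for $|S| \ge 2$. Their span $\mathcal H$ is as in
\ref{layer}, and for each $Y$ there is $h_Y \in \mathcal H$ with
\begin{equation}\label{hY}
  (n-1)\int_L \Psi\,(h_Y)_S(\omega, m \bullet W) \ud\omega = Y(m) \qquad \text{whenever } \sup|m \bullet W| \le 1 .
\end{equation}

\emph{The reduced equation.} For $(h,\delta)$ near $0$ in $\mathcal H \times \R$ consider
\begin{equation}\label{scaled}
  \delta^{-1}\EL_{\psi_\tau}(\delta U) + \delta^{-1}\EL_{f_{h,\delta}}(\delta U) = 0 .
\end{equation}
By \ref{linear} and \ref{layer} the left-hand side is smooth across $\delta = 0$, where it equals
\begin{equation}\label{limit}
  aU_{tt} + P_1U_t + P_0U + h_{SS}\,(U_t + U_{tt}) + (n-1)h_S ,
\end{equation}
the derivatives of $h$ being evaluated at $(\omega,U+U_t)$. It is affine in $U_{tt}$, with coefficient close
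to $a > 0$. Solving for $U_{tt}$, we write \eqref{scaled} for $V = (U,U_t)$ as
\[
  V' = T_\tau V + R(V,h,\delta), \qquad R(\cdot,0,0) = 0 .
\]
The first component of $R$ is zero. The second is a smooth $G$-equivariant function of $\omega$, $U$,
$\nabla U$, $\nabla^2U$, $U_t$, $\nabla U_t$ and the parameters. Since $p + 2 > \frac12\dim L$, the map $R$ is
smooth near $0$ with values in $\mathcal X$. Apply \ref{centre} to obtain $\Xi$ of class $\cnt{k+2}$ and the
reduced field
\[
  \mathcal R(m,h,\delta) = \Pi R\bigl(m + \Xi(m,h,\delta),h,\delta\bigr).
\]
For $(h,\delta) = (0,0)$ every small element of $\ker T_\tau$ is a constant solution, so $\Xi(m,0,0) = 0$.
Choose $\rho$ so small that this identity and the conclusions of \ref{centre} hold for $|m| \le 2\rho$, and
that the $2$-jet of $m \bullet W$ is bounded by $1/2$ there. Note that $\rho$ does not depend on $Y$.

By \eqref{limit}, the second component of $R(m,h,0)$ is $-(n-1)h_S/(a + h_{SS})$, evaluated at
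$(\omega,m \bullet W)$. Since $R(\cdot,0,0) = 0$, the derivative of $\Xi$ does not enter that of $\mathcal R$ at
$(m,0,0)$, and we get
\[
  \mathcal R(m,0,0) = 0, \qquad
  \mathrm D_2\mathcal R(m,0,0)\,h = -(n-1)\int_L \Psi\,h_S(\omega,m \bullet W) \ud\omega .
\]
Now take
\[
  h = \varepsilon h_Y, \qquad \delta = \varepsilon^2, \qquad
  Y_\varepsilon = -\varepsilon^{-1}\mathcal R(\cdot,\varepsilon h_Y,\varepsilon^2).
\]
Taylor's formula and \eqref{hY} give $Y_\varepsilon = Y + O(\varepsilon)$ in $\cnt k(\mathbf B(0,\rho))$. Let $\phi$ be
the norm associated with $\psi_\tau$, $h$, $\delta$ in \ref{minimal}. By \ref{layer},
$\|\phi - \psi_\tau\|_{\cnt2} = O(\varepsilon)$.

\emph{The solutions.} Suppose $m(t) = \Phi(-\varepsilon t,m)$ stays in $\mathbf B(0,\rho)$. It solves the reduced
equation, so $(U,U_t) = m(t) + \Xi(m(t),h,\delta)$ solves \eqref{scaled}. Put $u_m = \delta U$. Both
$\Xi(m(t),h,\delta)$ and the $t$-derivative of $(U,U_t)$ are $O(\varepsilon)$ in $\mathcal Z$. This gives (4), and
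also $|j^2u_m| \le \delta$ for small $\varepsilon$. Hence (1) follows from \ref{minimal}, and $u_m$ is smooth by
elliptic regularity. Continuity in (2) is clear, and injectivity follows from $m = \Pi(U,U_t)|_{t=0}$.
Finally, $u_m(\cdot - t,\cdot) = u_{\Phi(\varepsilon t,m)}$, which is (3) by \ref{graphs}.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of \ref{main}]
For the statement in $\R^4$, choose $J \ge 1$ so that $M$ embeds in $\R^d$ with $d = 2^{J+1}$. For the
statement in $\R^{2p}$, let $d = p$. We may assume $M \subseteq \mathbf U(0,1)$. Let $\mathcal V$ be as in
\ref{persist}, and let $Y_0 \in \mathcal V$ be a polynomial field of degree at most $D$, where $D \ge 1$.
Lemma \ref{torus}, respectively \ref{spheres}, provides a $D$-admissible triple with this value of $d$.

Fix a small $\tau \ne 0$ and apply \ref{realise}, with $k+1$ in place of $k$, to the field
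$m \mapsto \rho Y_0(m/\rho)$. For small $\varepsilon$ the field $m \mapsto \rho^{-1}Y_\varepsilon(\rho m)$ belongs to
$\mathcal V$. Let $M'$ be its invariant manifold, $\iota : M \to M'$ the inverse of the nearest point
projection, and $Y' \in \mathcal U$ the induced field on $M$. The sets
\[
  E_m = E_{u_{\rho\iota(m)}}, \qquad m \in M,
\]
have properties (1)--(3) by \ref{realise}. If $q = 2$, then $\sqrt2\,\phi$ has the same minimisers as $\phi$, and
it is as close in $\cnt2$ to the Euclidean norm as we wish, provided $\tau$ and then $\varepsilon$ are chosen small.
\end{proof}

\begin{proof}[Proof of \ref{periodic}]
Apply \ref{main} in $\R^4$ or $\R^8$ to a nowhere vanishing field on a circle, with $\mathcal U$ consisting of
nowhere vanishing fields. The flow of $Y'$ is periodic and has no fixed point. Hence $rE_m = E_m$ for some
$0 < r < 1$, the blow-ups of $E_m$ are the sets $E_{m'}$ with $m' \in M$, and none of them is a cone.

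To pass from $\R^{2p}$ to $\R^{2p} \times \R^j$, choose a smooth even function $g$ on $\R^{2p}$ with positive
definite Hessian which equals $\phi^2$ where $\phi \ge 1/2$. One may take a regularised maximum of $\phi^2$ and
$c(1+|\nu|^2)$ with $c > 0$ small. If $\phi$ is $\cnt2$-close to the Euclidean norm, interpolate instead between
$\phi^2$ and $|\nu|^2$ with a fixed cut-off. Let $\hat\phi$ be the norm with unit ball
$\{(\nu,\nu') : g(\nu) + |\nu'|^2 \le 1\}$. It is smooth and uniformly convex, and in the second case it is
$\cnt2$-close to the Euclidean norm. Since $\hat\phi(\nu,\nu') \ge \hat\phi(\nu,0) = \phi(\nu)$, slicing shows that
$E_m \times \R^j$ is $\hat\phi$-minimising. Its blow-ups at $0$ are the sets $E_{m'} \times \R^j$.

The last assertion follows, because $t \mapsto \mathcal M(e^tE)$ is periodic, so it is constant if it is monotone.

It remains to treat the density for $n = 3$. Embed the circle in $\R^d$ so that
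$\max_M|m| > 3\min_M|m| > 0$. We may arrange that the periodic orbit $\rho M'$ satisfies
$\max|m| > 2\min|m| > 0$. Let $u = u_m$ with $m \in \rho M'$. By \eqref{expansion}, the Lagrangian of the Euclidean
norm is
\[
  \sqrt2\,\bigl(1 + |\nabla u|^2 - u^2 + \tfrac12(u+u_t)^2 + O_3\bigr).
\]
On $\partial E_u$ the ball $\mathbf B(0,\sqrt2)$ is given by $e^{2t}(1+u^2) \le 1$, that is, by
$t \le -\frac12u(0,\omega)^2 + O(\varepsilon^6)$. Integrating against $e^{3t}\ud t \ud\omega$ and using
\ref{realise}(4), we find, uniformly in $m$,
\[
  \HM^3\bigl(\partial E_u \cap \mathbf B(0,\sqrt2)\bigr)
  = \frac{\sqrt2}{3}\Bigl(4\pi^2 + \varepsilon^4\int_L \bigl(|\nabla(m \bullet W)|^2 - 2(m \bullet W)^2\bigr) + o(\varepsilon^4)\Bigr).
\]
As $\tau \to 0$ the quadratic form given by the integral tends to $2\pi^2(q-2)|m|^2$, which is positive
definite. So for small $\tau$, and then small $\varepsilon$, the left-hand side is not constant along the orbit.
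Therefore $r^{-3}\HM^3(\partial E_u \cap \mathbf B(0,r))$ is a nonconstant periodic function of $\log r$.
\end{proof}

\begin{proof}[Proof of \ref{chaos}]
Let $Y$ generate the suspension of a hyperbolic automorphism of a torus of dimension at least $j$. This is a
transitive Anosov flow with positive topological entropy and no fixed point. It is structurally stable
\cite{An}, so all fields in some $\cnt1$-neighbourhood $\mathcal U$ of $Y$ share these properties. Apply
\ref{main} and choose $m$ whose $\omega$-limit set under $Y'$ is $M$. The blow-ups of $E_m$ at $0$ are then all
the sets $E_{m'}$ with $m' \in M$.
\end{proof}

\end{document}
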